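\documentclass[a4paper,reqno]{amsart}
\usepackage{amssymb,amsthm,enumitem}
\usepackage[colorlinks=true]{hyperref}
\setlist[enumerate]{leftmargin=*,label=(\roman*),align=left}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathcal C}
\newcommand{\cX}{\mathcal X}
\newcommand{\cM}{\mathcal M}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Extremals down to the critical regularity]{Extremals, geodesics and Jacobi fields down to the critical regularity $\cC^{1,1/2}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
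We prove that a second order equation with bounded force has a unique and stable flow, defined almost everywhere, as soon as the force has more than half a derivative in the position variable. In particular, every $\cC^{1,\alpha}$ metric with $\alpha>1/2$ has a canonical geodesic flow. Its curvature is only a distribution, yet along almost every geodesic the Jacobi equation is well posed, it describes the derivative of the flow, and Jacobi's theorem on conjugate points holds. The exponent $1/2$ is sharp: below it, geodesics can branch for a set of initial vectors of positive measure.
\end{abstract}

\maketitle

\section{Introduction and motivations}

The classical calculus of variations uses two derivatives of the Lagrangian. They make the Euler-Lagrange equation uniquely solvable, and they supply the coefficients of the Jacobi equation. For a metric $g$ this leads to the class $\cC^{1,1}$, where the exponential map is still locally bi-Lipschitz \cite{KSS,Min}. In $\cC^{1,\alpha}$, for every $\alpha<1$, geodesics can branch and can fail to be locally shortest \cite{Har,HW,SS}. Work on rough spacetimes therefore has to do without a geodesic flow, see e.g.\ \cite{CGHKS}.

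Lecke, Luperi Baglini and Giordano \cite{LLG} point out that the Jacobi equation is problematic even in $\cC^{1,1}$, because curvature is defined only almost everywhere and a curve is a null set. Below $\cC^{1,1}$, curvature need not be a function at all. Their remedy is to regard $g$ as a generalized smooth function, represented by a net $(g_\eps)$ of smooth metrics. They develop the calculus of variations there and return by taking standard parts, i.e.\ limits as $\eps\to0$. This raises a basic question: for which $g$ do the geodesics and Jacobi fields of such a net have limits that depend on $g$ alone?

We show that, once a null set of initial vectors is discarded, the dividing line is $\cC^{1,1/2}$. No curvature bound is involved. \emph{For $\alpha>1/2$, a $\cC^{1,\alpha}$ metric on a closed $n$-manifold has exactly one measure preserving geodesic flow. The flows and Jacobi fields of its regularizations converge in measure, and almost every geodesic stops minimizing after a conjugate point} (Thm.~\ref{thm:geo}). If $\alpha>1-1/n$, almost every vector is tangent to only one geodesic, and this geodesic is locally shortest. On surfaces, this covers the whole range $\alpha>1/2$. Conversely, \emph{there is a metric on the torus, of class $\cC^{1,\alpha}$ for all $\alpha<1/2$, for which uniqueness fails on a set of positive measure} (Thm.~\ref{thm:sharp}).

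The positive results come from a theorem on general second order equations
\begin{equation}\label{eq:ode}
\ddot u=F(t,u,\dot u),\qquad u:[0,1]\to\R^d,
\end{equation}
where $F$ and $F_v$ are bounded and have Sobolev regularity $H^s$, $s>1/2$, in the position variable (Thm.~\ref{thm:flow}). The mechanism is as follows. Integration along straight lines gains half a derivative on average. We need the same gain along the solutions of \eqref{eq:ode}, whose dependence on the data is not known in advance. We prove that if the relative velocity of two solutions obeys a H\"older estimate with exponent $\theta\le1$, then integration along solutions gains $\theta/2$ derivatives, up to logarithms. Applied to $F$ itself, this improves $\theta$ to almost $s+\theta/2$. The iteration reaches the Lipschitz exponent $\theta=1$ exactly when $s>1/2$.

The paper is organized as follows. Section \ref{sec:basic} fixes the notation, and Section \ref{sec:prelim} contains the smoothing estimate. We construct the flow in Section \ref{sec:flow} and differentiate it in Section \ref{sec:jacobi}. Section \ref{sec:second} treats the second variation and Jacobi's theorem. Section \ref{sec:geo} contains the application to metrics and the counterexample.

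Our results relate to earlier work in the following way.
\begin{enumerate}
\item The theory of DiPerna-Lions \cite{DL}, Bouchut \cite{Bou} and Ambrosio \cite{Amb} requires a full derivative of $F$, in $L^1$ or as a measure. The closest work, and to our knowledge the best result for general forces with less than one derivative, is due to Champagnat and Jabin \cite{CJ}. They treat $\ddot u=F(u)$ with $F\in H^{3/4}\cap L^\infty$ by exploiting oscillations along trajectories, and they also discuss the role of the exponent $1/2$. See \cite{JM} for electromagnetic forces. We reach every $s>1/2$ and allow dependence on time and velocity. The latter is essential for geodesics.
\item For straight lines, the gain of half a derivative is dual to the averaging lemma of \cite{GLPS}. With a rough force, the standard gain is $1/4$ \cite{DL2}. The positive commutator in Thm.~\ref{thm:smooth} is a Gaussian version of that of Jabin, Lin and Tadmor \cite{JLT}. The new steps are the estimate of the force term on pairs of trajectories and the iteration.
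\item Measures on curves are used as in \cite{Amb}, and Thm.~\ref{thm:flow}(iv) has the form of the estimates of Crippa and De Lellis \cite{CD}. Integrating a rough field along a path before perturbing the path is an idea from regularization by noise \cite{Dav,CG}. The substitution that makes sense of our Jacobi equation is familiar from singular Sturm-Liouville theory \cite{SaSh}.
\item The counterexample uses a cascade of shifts by half a period, an idea taken from alternating shear flows \cite{CCS}. Here the shears are produced by thin lenses in a conformally flat metric.
\end{enumerate}

\section{Basic notions}\label{sec:basic}

\subsubsection*{Families of curves}

We write $z=(x,v)\in\R^{2d}$ and $\cC:=\cC^1([0,1],\R^d)$. For a Lipschitz curve $u$ we set $\bar u:=(u,\dot u)$, and $f(\bar u)$ stands for $t\mapsto f(t,u(t),\dot u(t))$. A \emph{solution} of \eqref{eq:ode} is a curve $u\in\cC$ with $\dot u(t)=\dot u(0)+\int_0^tF(\bar u)$. The letter $J$ denotes a compact subinterval of $[0,1]$, and
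\[
D_J(\eta):=\sup_J|\eta|+|J|\sup_J|\dot\eta|,\qquad\|\eta\|:=D_{[0,1]}(\eta).
\]

\begin{defn}
\begin{enumerate}
\item A Borel measure $\Pi$ on $\cC$ is a \emph{diffuse family}, with constant $\Lambda$, if $\Pi(\cC)\le\Lambda$ and $\Pi\{u:\bar u(t)\in A\}\le\Lambda|A|$ for all $t$ and all Borel sets $A\subseteq\R^{2d}$.
\item A property holds for \emph{almost every solution} if it holds $\Pi$-a.e.\ for each diffuse family $\Pi$ concentrated on solutions.
\item Let $0\le\theta\le1$ and $K\ge1$. A set $S\subseteq\cC$ is \emph{$(\theta,K)$-coherent} if for all $u,w\in S$ and all $J$, the difference $\eta=w-u$ satisfies
\[
\osc_J\dot\eta:=\sup_{t,t'\in J}|\dot\eta(t)-\dot\eta(t')|\le K\,D_J(\eta)^\theta .
\]
\end{enumerate}
\end{defn}

\subsubsection*{Forces and their regularizations}

For a vector valued function $f$ on $[0,1]\times\R^{2d}$, put $\|f\|_*^2:=\|f\|_{L^2}^2+\|f_v\|_{L^2}^2$.

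\begin{defn}
Let $0<s<1$. The space $\cX^s$ consists of the compactly supported Borel functions $f$ that are $\cC^1$ in $v$ and satisfy
\[
\|f\|_{\cX^s}:=\sup(|f|+|f_v|)+\|(1-\Delta_x)^{s/2}f\|_*<\infty .
\]
We write $f\in\cX^s_c$ if, in addition, $f$ and $f_v$ are continuous.

A \emph{regularization} of $f$ is a net $(f^\eps)$ of Borel functions, each $\cC^1$ in $z$ with bounded derivative, such that $|f^\eps|+|f^\eps_v|$ is uniformly bounded and $f^\eps\to f$ in $L^1_{\rm loc}$. It is \emph{strong} if it is bounded in $\cX^s$ and $f^\eps\to f$, $f^\eps_v\to f_v$ uniformly.
\end{defn}

Convolution in $z$ gives a regularization, which is strong if $f\in\cX^s_c$. A compactly supported $f$ lies in $\cX^s_c$ for all $s<\alpha$ if $f,f_v$ are continuous and uniformly $\alpha$-H\"older in $x$.

\subsubsection*{Frequency decomposition along a curve}

The letters $\mu,\nu$ range over $1,2,4,\dots$, and $(\xi,\zeta)$ is dual to $(x,v)$ under the unitary Fourier transform. Fix a smooth radial function $\varphi$ that equals $1$ for $|\xi|\le1$ and $0$ for $|\xi|\ge2$. Let $f_{\le\mu}$ be obtained from $f$ by the multiplier $\varphi(\xi/\mu)$, and set $f_1:=f_{\le1}$, $f_\mu:=f_{\le\mu}-f_{\le\mu/2}$. Then $\|f_\mu\|_*\le C\mu^{-s}\|f\|_{\cX^s}$. Applying $\partial_x^\beta$ to $f_\mu$ costs at most a factor $(2\mu)^{|\beta|}$, both in $\|\cdot\|_*$ and in the supremum norm. We define
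\begin{gather*}
\cM_Jf(u):=\sup_{J'\subseteq J}\Big|\int_{J'}f(\bar u)\dd t\Big|,\\
m^f_{\mu,J}:=\sum_{\beta\in\mathbb N^d}\frac{1+|\beta|}{\beta!\,\mu^{|\beta|}}\,\cM_J(\partial_x^\beta f_\mu),\qquad
G^f_\theta:=\sum_\mu\mu^\theta m^f_\mu ,
\end{gather*}
omitting $J$ when $J=[0,1]$. By convention, $G^f_\theta(u):=\infty$ unless $f_{\le\mu}(\bar u)\to f(\bar u)$ a.e.\ on $[0,1]$. Since $f_{\le\mu}\to f$ a.e., the curves so excluded are negligible for every diffuse family.

\section{Preliminary results on integration along curves}\label{sec:prelim}

The quantity $m^f_\mu(u)$ also controls the integral of $f_\mu$ along curves within one wavelength of $u$.

\begin{lem}\label{lem:taylor}
Let $f\in\cX^s$, $u\in\cC$, $J'\subseteq J$, let $\eta$ be Lipschitz and $D:=D_J(\eta)$. Then
\begin{equation}\label{eq:parts}
\Big|\int_{J'}\partial_x^\beta f_\mu(\bar u)\,\eta^\beta\Big|\le(1+|\beta|)D^{|\beta|}\cM_J(\partial_x^\beta f_\mu)(u).
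\end{equation}
If $\mu D\le1$, then for $k=0,1,2$
\begin{equation}\label{eq:taylor}
\Big|\int_{J'}\Big(f_\mu(t,u+\eta,\dot u)-\sum_{|\beta|<k}\partial_x^\beta f_\mu(\bar u)\frac{\eta^\beta}{\beta!}\Big)\Big|\le(\mu D)^k\,m^f_{\mu,J}(u).
\end{equation}
\end{lem}

\begin{proof}
On $J$, the function $\eta^\beta$ is bounded by $D^{|\beta|}$ and has total variation at most $|\beta|D^{|\beta|}$. So \eqref{eq:parts} follows by integration by parts. The Taylor series of $f_\mu$ in $x$ converges uniformly for bounded increments. Summing \eqref{eq:parts} over $|\beta|\ge k$ gives \eqref{eq:taylor}.
\end{proof}

Let $w=u+\eta$ and $0<D\le1$, and choose $\nu$ with $\nu\le1/D<2\nu$. We will use the lemma together with the splitting
\begin{equation}\label{eq:split}
\begin{split}
f(\bar w)-f(\bar u)={}&\big[f_{\le\nu}(t,w,\dot w)-f_{\le\nu}(t,w,\dot u)\big]\\
&+\sum_{\mu\le\nu}\big[f_\mu(t,u+\eta,\dot u)-f_\mu(\bar u)\big]+\sum_{\mu>\nu}\big[f_\mu(\bar w)-f_\mu(\bar u)\big].
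\end{split}
\end{equation}
By bounded convergence, it can be integrated term by term if $f$ is continuous, or if $G^f_\theta$ is finite at $u$ and $w$.

The following estimate is the core of the paper. It involves no differential equation.

\begin{thm}\label{thm:smooth}
Let $\Pi$ be diffuse with constant $\Lambda$ and concentrated on a $(\theta,K)$-coherent set. Then for all $f\in\cX^s$
\begin{equation}\label{eq:m}
\|m^f_{\mu,J}\|^2_{L^2(\Pi)}\le C\Lambda K\mu^{-\theta}\log^3(2\mu)\,\|1_Jf_\mu\|_*^2 .
\end{equation}
Consequently, for $\theta'<s+\theta/2$ and with $C$ depending also on the exponents,
\begin{equation}\label{eq:G}
\|G^f_{\theta'}\|^2_{L^2(\Pi)}\le C\Lambda K\|f\|^2_{\cX^s}.
\end{equation}
\end{thm}

\begin{proof}
We may assume $\Lambda=1$. Let $\psi$ be a component of $1_J\partial_x^\beta f_\mu$. By Minkowski's inequality, both claims follow from
\begin{equation}\label{eq:max}
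\|\cM\psi\|^2_{L^2(\Pi)}\le CK\mu^{-\theta}\log^3(2\mu)\,\|\psi\|_*^2 .
\end{equation}
For $\mu=1$ this is the Cauchy-Schwarz inequality. So let $\mu\ge2$ and $r:=1/\mu$.

Take a real $\sigma\in L^2(\Pi)$ of norm one, and let $h(t,\cdot)$ be the density of the image of $\sigma\Pi$ under $u\mapsto\bar u(t)$. Since $\Pi$ is diffuse, $\|h(t,\cdot)\|_{L^2}\le1$. Set
\[
\kappa:=e^{-(|x|^2+|v|^2)/2},\qquad k:=(x\cdot v)\,\kappa,\qquad l:=v\cdot\nabla_xk ,
\]
and, for $r\le a\le1$,
\[
E(a):=(ra)^{-d}\int_0^1\!\!\iint l\Big(\frac{x'-x}r,\frac{v'-v}a\Big)h(t,z)h(t,z')\dd z\dd z'\dd t .
\]

\emph{Step 1: $|E(a)|\le C\delta$, where $\delta:=Kr^\theta/a$.} Since $|E(a)|\le\|l\|_{L^1}$, we may assume $\delta\le1/100$. Put $\tau:=r/a\le\delta$. For $u,w$ in the coherent set, let $\eta:=w-u$ and $Z=(X,V):=(\eta/r,\dot\eta/a)$. Then $\dot X=V/\tau$ and
\[
E(a)=(ra)^{-d}\iint\sigma(u)\sigma(w)\int_0^1l(Z)\dd t\dd\Pi(u)\dd\Pi(w).
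\]
On an interval $[t_0,t_1]$ of length at most $\tau$, we compare $Z$ with the free motion
\[
Z^0(t):=\big(X(t_0)+(t-t_0)V(t_0)/\tau,\;V(t_0)\big).
\]
Let $N:=1+\sup_{[t_0,t_1]}|Z|$ and $N_0:=1+|Z(t_0)|$. Coherence gives $\osc V\le K(2rN)^\theta/a\le2\delta N$, so $|Z-Z^0|\le4\delta N$. Moreover, $|Z^0|$ stays within a factor $2$ of $|Z(t_0)|$. Hence $N\le3N_0$ and $|Z-Z^0|\le12\delta N_0$, and $1+|\cdot|\ge N_0/4$ on the segment from $Z^0(t)$ to $Z(t)$.

Now $l(Z^0)=\tau\frac{\mathrm d}{\mathrm dt}k(Z^0)$, and $k,l$ are Schwartz functions. With $\omega(Z):=(1+|Z|)^{-2d-1}$, the mean value theorem yields
\[
\Big|\int_{t_0}^{t_1}l(Z)\dd t-\tau\big[k(Z)\big]_{t_0}^{t_1}\Big|\le C\tau\delta\,\omega(Z(t_0)).
\]
Divide $[0,1]$ into $\lceil1/\tau\rceil$ equal intervals with left endpoints $t_i$. The terms containing $k$ telescope, so
\[
\Big|\int_0^1l(Z)\dd t\Big|\le C\tau\,\omega(Z(0))+C\tau\,\omega(Z(1))+C\tau\delta\sum_i\omega(Z(t_i)).
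\]
For fixed $t$, the kernel $(ra)^{-d}\omega(Z(t))$ is symmetric in $(u,w)$, and its $\Pi$-integral in either variable is at most $\|\omega\|_{L^1}$. Schur's test gives $|E(a)|\le C(\tau+\delta)\le C\delta$.

\emph{Step 2: positivity.} We have $\hat k=-(\xi\cdot\zeta)\kappa$, and therefore
\[
\hat l=-\xi\cdot\nabla_\zeta\hat k=\big(|\xi|^2-(\xi\cdot\zeta)^2\big)\kappa\ge|\xi|^2(1-|\zeta|^2)\kappa .
\]
With $p(\xi):=|r\xi|^2e^{-|r\xi|^2/2}\le1$, Plancherel's theorem gives
\[
(2\pi)^{-d}E(a)=\int\hat l(r\xi,a\zeta)|\hat h|^2\ge\frac{\mathrm d}{\mathrm da}\int p(\xi)\,ae^{-a^2|\zeta|^2/2}|\hat h|^2,
\]
where the integrals are over $(t,\xi,\zeta)$. We integrate over $a\in[r,b]$ and use Step 1:
\[
\int p(\xi)\,be^{-b^2|\zeta|^2/2}|\hat h|^2\le r+CKr^\theta\log\mu\qquad(r\le b\le1).
\]
For $0<b<r$ the same bound is trivial. Since $\int_0^1be^{-b^2|\zeta|^2/2}\dd b\ge c/(1+|\zeta|^2)$, we obtain
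\[
\int_{\mu/2\le|\xi|\le2\mu}\frac{|\hat h|^2}{1+|\zeta|^2}\le CK\mu^{-\theta}\log\mu .
\]
The function $\hat\psi$ is supported in this range of $\xi$, and $\int\sigma(u)\int_0^1\psi(\bar u)\dd t\dd\Pi=\int h\psi$. By Cauchy-Schwarz and duality,
\begin{equation}\label{eq:fixed}
\int\Big|\int_0^1\psi(\bar u)\dd t\Big|^2\dd\Pi\le CK\mu^{-\theta}\log\mu\,\|\psi\|_*^2 .
\end{equation}

\emph{Step 3: the supremum over intervals.} Every interval is a union of at most two dyadic intervals of each length $2^{-i}\ge r$, and of at most two pieces contained in dyadic intervals of length $r$. Summing over dyadic intervals $J'$, we get
\[
\cM\psi(u)\le2\sum_{2^{-i}\ge r}\Big(\sum_{|J'|=2^{-i}}\Big|\int_{J'}\psi(\bar u)\Big|^2\Big)^{1/2}+2\Big(r\int_0^1|\psi(\bar u)|^2\Big)^{1/2}.
\]
Estimate \eqref{eq:fixed} applies to each $1_{J'}\psi$, and for fixed $i$ the numbers $\|1_{J'}\psi\|_*^2$ add up to $\|\psi\|_*^2$. The last term has norm at most $2r^{1/2}\|\psi\|_*$ in $L^2(\Pi)$. This proves \eqref{eq:max}.
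\end{proof}

\section{Existence and uniqueness of the flow}\label{sec:flow}

In this section and the next, $1/2<s<1$ and $F\in\cX^s$. For solutions of \eqref{eq:ode}, the conclusion of Thm.~\ref{thm:smooth} feeds back into its hypothesis.

\begin{lem}\label{lem:coh}
Let $0\le\theta\le1$ and $K\ge1$. The solutions with $G^F_\theta\le K$ form a $(\theta,CK)$-coherent set, where $C$ depends only on $d$ and $\|F\|_{\cX^s}$.
\end{lem}

\begin{proof}
Let $u,w$ be two such solutions and $D:=D_J(w-u)$. We have to bound $\int_{J'}(F(\bar w)-F(\bar u))$ for $J'\subseteq J$. The cases $D=0$ and $D>1$ are trivial. Otherwise we use \eqref{eq:split}. The first bracket contributes at most $CD$, since $F_v$ is bounded. By \eqref{eq:taylor}, the two sums contribute at most
\[
\sum_{\mu D\le1}\mu D\,m^F_\mu(u)+\sum_{\mu D>1}\big(m^F_\mu(u)+m^F_\mu(w)\big)\le D^\theta\big(G^F_\theta(u)+G^F_\theta(w)\big).\qedhere
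\]
\end{proof}

\begin{prop}\label{prop:boot}
Let $\Pi$ be a diffuse family of solutions with constant $\Lambda$, and let $\|F\|_{\cX^s},\|f\|_{\cX^s}\le\Lambda$. For every $\theta'<s+1/2$ there is $C=C(d,s,\theta',\Lambda)$ such that
\begin{equation}\label{eq:tail}
\Pi\{G^f_{\theta'}>K\}\le C/K\qquad\text{for all }K\ge1 .
\end{equation}
\end{prop}

\begin{proof}
Call $\theta\in[0,1]$ \emph{attained} if for each $K\ge1$ there is a $(\theta,CK)$-coherent Borel set whose complement has measure at most $C/K$. Since $F$ is bounded, $0$ is attained.

Suppose that $\theta$ is attained and $\theta'<s+\theta/2$. We apply \eqref{eq:G} to the restriction of $\Pi$ to the coherent set. Chebyshev's inequality gives $\Pi\{G^f_{\theta'}>K\}\le C/K+CK/K^2$, which is \eqref{eq:tail} for this $\theta'$. If $0\le\theta'\le1$, the choice $f=F$ and Lem.~\ref{lem:coh} show that $\theta'$ is attained.

On $[0,1]$ we have $s+\theta/2\ge\theta+(s-1/2)$. Hence $1$ is attained after finitely many steps, and one more step proves the claim.
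\end{proof}

We call a solution $u$ \emph{regular} if $G^F_1(u)<\infty$. This is a property of the single curve $u$.

\begin{thm}\label{thm:flow}
Let $s>1/2$ and $F\in\cX^s$.
\begin{enumerate}
\item For a.e.\ $z\in\R^{2d}$ there is exactly one regular solution $U(z)$ with initial data $z$. The maps $\Phi_t(z):=\overline{U(z)}(t)$ satisfy $C^{-1}|A|\le|\Phi_t^{-1}(A)|\le C|A|$ for all Borel sets $A$.
\item Every diffuse family of solutions is concentrated on the curves $U(z)$.
\item For every regularization of $F$, the classical solution maps $U^\eps:\R^{2d}\to\cC$ converge to $U$ locally in measure.
\item For every ball $B$ and every $K\ge1$, the map $U$ is $e^{CK}$-Lipschitz on $B$ outside a set of measure at most $C_B/K$.
\end{enumerate}
\end{thm}

\begin{proof}
Let $\eta$ be the difference of two curves in a $(1,K)$-coherent set. If $t_0\in J$ and $|J|\le1/(4K)$, then
\[
\sup_J|\dot\eta|\le|\dot\eta(t_0)|+K|\eta(t_0)|+\tfrac12\sup_J|\dot\eta| .
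\]
So $|\dot\eta|+K|\eta|$ changes at most by a factor $4$ on $J$, and
\begin{equation}\label{eq:lip}
\|\eta\|\le e^{CK}|\bar\eta(t_0)|\qquad\text{for all }t_0\in[0,1].
\end{equation}
By Lem.~\ref{lem:coh}, the map $u\mapsto\bar u(0)$ is thus injective on the Borel set of regular solutions. Its inverse $U$ is Borel by the Lusin-Souslin theorem. Prop.~\ref{prop:boot} now gives (ii).

Take a regularization $(F^\eps)$ and a ball $B$. The divergence of $(v,F^\eps)$ is uniformly bounded, so the Jacobians of the classical flows are uniformly bounded above and below. Hence the images $\Pi^\eps$ of Lebesgue measure on $B$ under $U^\eps$ are uniformly diffuse. They are carried by a fixed compact subset of $\cC$, and every weak limit $\Pi$ as $\eps\to0$ is diffuse. For continuous $\tilde F$ we have
\[
\int\sup_t\Big|\dot u(t)-\dot u(0)-\int_0^t\tilde F(\bar u)\Big|\dd\Pi^\eps\le C\|F^\eps-\tilde F\|_{L^1},
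\]
with the norm taken over a fixed bounded set. Passing to the limit and then letting $\tilde F\to F$ in $L^1$, we see that $\Pi$ is concentrated on solutions.

By (ii), $U$ is therefore defined a.e.\ on $B$, and $\Pi$ is the image of Lebesgue measure under $U$. In particular, the whole net $\Pi^\eps$ converges. Testing with $u\mapsto\min(1,\|u-\tilde U(\bar u(0))\|)$, where $\tilde U$ is continuous and close to $U$ in $L^1(B,\cC)$, gives (iii). The Jacobian bounds pass to the limit, which completes (i). Finally, (iv) follows from \eqref{eq:tail}, Lem.~\ref{lem:coh} and \eqref{eq:lip}.
\end{proof}

Thus a property holds for almost every solution if and only if it holds for $U(z)$ for a.e.\ $z$.

\section{Jacobi fields}\label{sec:jacobi}

We now assume $F\in\cX^s_c$ and fix $\vartheta\in(1,s+1/2)$. If $f\in\cX^s_c$, then $G^f_\vartheta(u)<\infty$ for almost every solution $u$. For such $u$, the series
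\[
W^f_u(t):=\sum_\mu\int_0^t\partial_xf_\mu(\bar u)
\]
converges uniformly. \emph{The distribution $f_x$ thus has a restriction to $u$, namely the derivative of the continuous function $W^f_u$.} It depends only on the values of $f$ near the curve, because $\hat\varphi$ decreases rapidly. For Lipschitz $\eta$ we put
\[
A^f_u\eta(t):=W^f_u(t)\eta(t)+\int_0^t\big(f_v(\bar u)-W^f_u\big)\dot\eta .
\]
If $f$ is smooth, this equals $\int_0^t(f_x(\bar u)\eta+f_v(\bar u)\dot\eta)$.

\begin{defn}
A \emph{Jacobi field} along $u$ is a curve $Y\in\cC$ with $\dot Y=\dot Y(0)+A^F_uY$. A time $t>0$ is \emph{conjugate} to $0$ if a non-zero Jacobi field vanishes at $0$ and at $t$.
\end{defn}

With $W=W^F_u$ and $Z:=\dot Y-WY$, the Jacobi equation becomes
\begin{equation}\label{eq:system}
\dot Y=WY+Z,\qquad\dot Z=(F_v(\bar u)-W)(WY+Z).
\end{equation}
This is a linear system with continuous coefficients, so $Y$ exists and is unique for any given $\bar Y(t_0)$. Suppose that $\eta$ is $\cC^1$ on $J\ni t_0$ and that $\dot\eta=\text{const}+A^F_u\eta+e$ there. Gronwall's inequality for $(\eta,\dot\eta-W\eta-e)$ gives
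\begin{equation}\label{eq:gron}
\sup_J|\bar\eta-\bar Y|\le C_u\sup_J|e|,\qquad\text{where }\bar Y(t_0)=\bar\eta(t_0).
\end{equation}

\begin{lem}\label{lem:lin}
Let $f\in\cX^s_c$ and $G^f_\vartheta(u)<\infty$. For Lipschitz curves $w=u+\eta$ with $\|\eta\|\to0$,
\begin{equation}\label{eq:lin}
\sup_t\Big|\int_0^t\big(f(\bar w)-f(\bar u)\big)-A^f_u\eta(t)\Big|\le o(\|\eta\|)+\sum_{\mu\|\eta\|>1}\cM f_\mu(w).
\end{equation}
The last sum is at most $\|\eta\|^\vartheta G^f_\vartheta(w)$.
\end{lem}

\begin{proof}
Use \eqref{eq:split} with $D=\|\eta\|$. Since $f_v$ is uniformly continuous, the first bracket is $f_v(\bar u)\dot\eta+o(D)$. The rest of $A^f_u\eta$ equals $\sum_\mu\int_0^t\partial_xf_\mu(\bar u)\eta$. By Lem.~\ref{lem:taylor}, the remaining errors, apart from the sum in \eqref{eq:lin}, are at most
\[
\sum_{\mu D\le1}(\mu D)^2m^f_\mu(u)+\sum_{\mu D>1}(1+\mu D)m^f_\mu(u)\le2D^\vartheta G^f_\vartheta(u)=o(D).
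\]
The last assertion follows from $\cM f_\mu\le m^f_\mu$.
\end{proof}

We denote by $Y_z\,h$ the Jacobi field along $U(z)$ with initial data $h\in\R^{2d}$.

\begin{thm}\label{thm:diff}
Let $s>1/2$ and $F,f\in\cX^s_c$.
\begin{enumerate}
\item $U$ is approximately differentiable a.e., with differential $Y_z$. More precisely, the sets $E_K:=\{z:G^F_\vartheta(U(z))\le K\}$ exhaust $\R^{2d}$ up to a null set, and
\[
\|U(z')-U(z)-Y_z(z'-z)\|=o(|z'-z|)\qquad\text{as }E_K\ni z'\to z\in E_K .
\]
\item Let $(F^\eps)$, $(f^\eps)$ be strong regularizations. Then, locally in measure in $z$,
\[
\int_0^tf^\eps_x\big(\overline{U^\eps(z)}\big)\to W^f_{U(z)}(t)\ \text{ uniformly in }t,\qquad DU^\eps(z)\to Y_z .
\]
\end{enumerate}
\end{thm}

\begin{proof}
For $\eta=U(z')-U(z)$, we have $\|\eta\|\le e^{CK}|z'-z|$ by \eqref{eq:lip}. So (i) follows from Lem.~\ref{lem:lin} and \eqref{eq:gron}.

For (ii), split $f^\eps$ at a frequency $\nu$. The part $f^\eps_{\le\nu}$ gives a convergent integral by Thm.~\ref{thm:flow}(iii), since $\partial_xf^\eps_{\le\nu}$ converges uniformly to a function that is Lipschitz in $z$. The rest is at most $C\nu^{1-\vartheta}G^{f^\eps}_\vartheta(U^\eps(z))$. By Prop.~\ref{prop:boot} for $F^\eps$, this tends to zero in measure as $\nu\to\infty$, uniformly in $\eps$. The same holds for $f$, which proves the first claim. Taking $f=F$, the coefficients of \eqref{eq:system} converge, and hence so do its solutions.
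\end{proof}

In particular, $W^f_u$ does not depend on $\varphi$ for almost every solution $u$.

\subsection{Uniqueness among all solutions}

So far we have compared typical solutions with each other. For H\"older continuous forces, we can compare a typical solution with an arbitrary curve.

\begin{lem}\label{lem:frechet}
Let $f\in\cX^s_c$, and let $f,f_v$ be uniformly $\alpha$-H\"older in $x$, where $\frac d{d+1}<\alpha<1$. Then, for almost every solution $u$, the left hand side of \eqref{eq:lin} is $o(\|\eta\|)$ as $\eta\to0$ among all Lipschitz curves.
\end{lem}

\begin{proof}
We have $\sup(|f_\mu|+|\partial_vf_\mu|)+\|f_\mu\|_*\le C\mu^{-\alpha}$. Let $\Pi$ be a diffuse family of solutions with $G^F_1\le K$. It suffices to find $\delta>0$ such that, for $\Pi$-a.e.\ $u$,
\[
\sum_{\mu>\nu}\cM f_\mu(u+\eta)\le C_u\nu^{-1-\delta}\qquad\text{whenever }\|\eta\|\le1/\nu .
\]
The terms with $\mu>\bar\nu:=\nu^{(1+\delta)/\alpha}$ are handled by the supremum bound. In the others, we replace the velocity $\dot u+\dot\eta$ by $\dot u$, at a total cost $C\nu^{-1-\alpha}$.

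Let $\nu<\mu\le\bar\nu$ and $N:=\mu/\nu$. Divide $[0,1]$ into $4N$ equal intervals $J$. Choose a $1/(4\mu)$-net $\Sigma$ of the ball of radius $1/\nu$ in $\R^d$, with at most $CN^d$ points. For each $J$ there is $y\in\Sigma$ with $D_J(\eta-y)\le1/\mu$. Write $f^y:=f(t,x+y,v)$. By \eqref{eq:taylor} with $k=0$,
\[
\sup_{J'}\Big|\int_{J'}f_\mu(t,u+\eta,\dot u)\Big|\le H_{\mu,\nu}(u):=\sum_J\max_{y\in\Sigma}m^{f^y}_{\mu,J}(u).
\]
The right hand side does not depend on $\eta$, and \eqref{eq:m} with $\theta=1$ gives
\[
\|H_{\mu,\nu}\|^2_{L^2(\Pi)}\le4N\sum_{J,y}\|m^{f^y}_{\mu,J}\|^2_{L^2(\Pi)}\le C(\mu/\nu)^{d+1}\mu^{-1-2\alpha}\log^3(2\mu).
\]
Up to the logarithm, this bound is $\nu^{-1-2\alpha}$ at $\mu=\nu$, and $\nu^{-2-(d+1-d/\alpha)}$ at $\mu=\nu^{1/\alpha}$. Both exponents are less than $-2$. Hence, for small $\delta$, the series $\sum_\nu\nu^{1+\delta}\sum_{\nu<\mu\le\bar\nu}H_{\mu,\nu}$ converges in $L^2(\Pi)$, and so it is finite a.e.
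\end{proof}

\begin{thm}\label{thm:unique}
Let $F,F_v$ be uniformly $\alpha$-H\"older in $x$, with $\alpha>\frac d{d+1}$. For almost every solution $u$ there are $\rho,C>0$ with the following properties. Let $w$ be any solution on an interval $J$, and $\eta:=w-u$.
\begin{enumerate}
\item If $\bar\eta(t_0)=0$ for some $t_0\in J$, then $w=u$ on $J$.
\item If $|J|\le\rho$ and $\sup_J|\bar\eta|\le\rho$, then $\sup_J|\bar\eta|\le C|J|^{-1}\max_{\partial J}|\eta|$.
\end{enumerate}
In particular, \eqref{eq:ode} has exactly one solution for a.e.\ initial datum.
\end{thm}

\begin{proof}
Extend $\eta$ to $[0,1]$ by constants. By Lem.~\ref{lem:frechet}, on $J$ we have
\[
\dot\eta=\text{const}+A^F_u\eta+o\big(\sup\nolimits_J|\bar\eta|\big).
\]
If $\bar\eta(t_0)=0$, apply this to a small interval around $t_0$. Then \eqref{eq:gron} forces $\bar\eta=0$ there. So the zero set of $\bar\eta$ is open and closed, which is (i).

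For (ii), the same identity gives $\osc_J\dot\eta\le CD_J(\eta)+\frac14\sup_J|\bar\eta|$ if $\rho$ is small. Let $b:=\max_{\partial J}|\eta|$. The mean of $\dot\eta$ has norm at most $2b/|J|$, and $\sup_J|\eta|\le b+|J|\sup_J|\dot\eta|$. For small $\rho$, the terms with $\sup_J|\dot\eta|$ can be absorbed, and (ii) follows.
\end{proof}

\section{Second variation and Jacobi's theorem}\label{sec:second}

Let $1/2<\alpha<1$, and let $L$ be a function on $[0,1]\times\R^{2d}$ such that $L,L_v,L_{vv}\in\cC^{1,\alpha}_{\rm loc}$ and $L_{vv}$ is positive definite. We consider
\[
I(u):=\int_0^1L(t,u,\dot u)\dd t
\]
with fixed endpoints. Local minimizers refer to the topology of $\cC$. The extremals are the solutions of \eqref{eq:ode} with $F=L_{vv}^{-1}(L_x-L_{vt}-L_{vx}v)$.

For a smooth cut-off function $\chi$, both $\chi F$ and $f:=(\chi L)_x$ lie in $\cX^s_c$ for $s<\alpha$. A diffuse family is a countable sum of families confined to bounded sets, on which we can take $\chi=1$. So the preceding results apply to almost every extremal $u$.

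The matrix $W:=W^f_u$ is symmetric and plays the role of a primitive of $L_{xx}(\bar u)$. We define the \emph{accessory integral}
\[
Q(\eta):=\int_0^1P\dot\eta\cdot\dot\eta+2B\eta\cdot\dot\eta\dd t,\qquad P:=L_{vv}(\bar u),\quad B:=L_{vx}(\bar u)-W,
\]
for $\eta\in H^1_0$. For smooth $L$, an integration by parts turns it into the usual one.

\begin{lem}\label{lem:second}
\begin{enumerate}
\item Fix $\eta\in\cC\cap H^1_0$. For almost every extremal,
\[
I(u+\delta\eta)=I(u)+\tfrac12\delta^2Q(\eta)+o(\delta^2)\qquad\text{as }\delta\downarrow0 .
\]
\item If $\alpha>\frac d{d+1}$, then for almost every extremal, $I(u+\eta)=I(u)+\frac12Q(\eta)+o(\|\eta\|^2)$ as $\eta\to0$ among all Lipschitz curves in $H^1_0$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $R_\delta(t):=\int_0^t\big(L_x(\bar u+\delta\bar\eta)-L_x(\bar u)\big)$. The first variation vanishes at $u$, so
\[
\frac{\mathrm d}{\mathrm d\delta}I(u+\delta\eta)=\int_0^1\big(L_v(\bar u+\delta\bar\eta)-L_v(\bar u)-R_\delta\big)\cdot\dot\eta\dd t .
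\]
We linearize the $\cC^1$ function $L_v$ and replace $R_\delta$ by $\delta A^f_u\eta$, where $A^f_u\eta=W\eta+\int_0^tB^T\dot\eta$. After an integration by parts, the result is $\delta Q(\eta)$. Claim (ii) now follows from Lem.~\ref{lem:frechet}.

In case (i), Lem.~\ref{lem:lin} bounds the error by $o(\delta)+C\delta^\vartheta G^f_\vartheta(u+\delta\eta)$. Let $\Pi$ be a diffuse family of extremals carried by a $(1,K)$-coherent set. Translation by $\delta\eta$ preserves both diffuseness and coherence. So \eqref{eq:G} bounds $G^f_\vartheta(\cdot+\delta\eta)$ in $L^2(\Pi)$, uniformly in $\delta$. As $\vartheta>1$, the integral $\int_0^1\delta^{\vartheta-2}G^f_\vartheta(u+\delta\eta)\dd\delta$ is finite for $\Pi$-a.e.\ $u$. Hence the integral of the error from $0$ to $\delta$ is $o(\delta^2)$.
\end{proof}

\begin{thm}[Jacobi]\label{thm:jacobi}
Let $\alpha>1/2$. For almost every extremal $u$ the following holds.
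\begin{enumerate}
\item The Jacobi fields are the solutions of $\frac{\mathrm d}{\mathrm dt}(P\dot Y+BY)=B^T\dot Y$, the Euler-Lagrange equation of $Q$.
\item If some $t\in(0,1)$ is conjugate to $0$, then $u$ is not a local minimizer of $I$.
\item If $\alpha>\frac d{d+1}$ and no $t\in(0,1]$ is conjugate to $0$, then $u$ is a strict local minimizer.
\end{enumerate}
\end{thm}

\begin{proof}
(i) Let $u=U(z)$, where $z$ lies in, and is a density point of, the subset of $E_K$ on which $G^f_\vartheta\circ U\le K$. We differentiate the identity $[L_v(\bar w)]_0^t=\int_0^tL_x(\bar w)$, $w=U(z')$, along this set. By Thm.~\ref{thm:diff} and Lem.~\ref{lem:lin}, every Jacobi field satisfies $[P\dot Y+L_{vx}Y]_0^t=A^f_uY(t)$. This is the stated equation, and both solution spaces have dimension $2d$.

Since $P$ and $B$ are continuous and $P$ is positive definite, the classical theory of quadratic functionals applies \cite{Hes}. It says that $Q$ takes a negative value on $H^1_0$ if there is a conjugate point in $(0,1)$, and that $Q\ge c\|\cdot\|_{H^1}^2$ with $c>0$ if there is none in $(0,1]$.

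(ii) Apply Lem.~\ref{lem:second}(i) to a countable set of smooth variations that is dense in $H^1_0$.

(iii) Only the values of $L$ near $\bar u$ matter. So we may replace $L$ by $\chi_0(v)L(t,\varrho(x),v)+\Theta(v)$. Here $\varrho$ has compact support and is the identity on a large ball, $\chi_0$ is a cut-off function, and $\Theta$ is convex, vanishes on a large ball and grows quadratically. For suitable $\Theta$, the new $L_{vv}$ is uniformly positive, and $L_x$ and $F$ are bounded. Minimizers with given endpoints then exist on every interval and are extremals.

Take a uniform partition with mesh $\tau$. Given a competitor $w$, let $\tilde w$ agree with $w$ at the nodes and minimize between them. Put $\eta:=\tilde w-u$, and let $b$ be the maximum of $|\eta|$ at the nodes. Since $F$ is bounded, $\|\eta\|\le C(\tau+b/\tau)$. We first fix $\tau$ small, and then take $w$ so close to $u$ that Thm.~\ref{thm:unique}(ii) applies on each piece. It gives $\|\eta\|\le C_\tau b\le C_\tau\|\eta\|_{H^1}$. By Lem.~\ref{lem:second}(ii), for $w$ close to $u$,
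\[
I(w)\ge I(\tilde w)\ge I(u)+\tfrac c4\|\eta\|_{H^1}^2 .
\]
If $I(w)=I(u)$, then $w$ itself minimizes between the nodes. We may then take $\tilde w=w$ and conclude $w=u$.
\end{proof}

\section{Application to $\cC^{1,\alpha}$ Riemannian metrics}\label{sec:geo}

Let $M$ be a closed smooth manifold of dimension $n\ge2$. By a geodesic we mean a solution of the geodesic equation. For a Lipschitz metric, we fix a bounded Borel representative of the connection; diffuse families do not see this choice. Diffuse families of curves in $M$ are defined using the Liouville measure on $TM$.

\begin{thm}\label{thm:geo}
Let $g$ be a Riemannian metric on $M$ of class $\cC^{0,1}\cap H^{1+s}$, $s>1/2$. Let $g_\eps$ be smooth metrics that are bounded in $\cC^{0,1}$ and converge to $g$ in $W^{1,1}$.
\begin{enumerate}
\item For a.e.\ $z\in TM$ there is a complete geodesic $\gamma_z$ with initial vector $z$, such that $\Phi_t(z):=\dot\gamma_z(t)$ is a flow preserving the Liouville measure. Every diffuse family of geodesics is concentrated on the $\gamma_z$. In particular, up to null sets, $\Phi$ is the only measure preserving flow made of geodesics. The geodesic flows of $g_\eps$ converge to $\Phi$ locally in measure.
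\item Let $g\in\cC^{1,\alpha}$, $\alpha>1/2$. Then $\Phi_t$ is approximately differentiable a.e., and its differential is given by Jacobi fields. If the $g_\eps$ are bounded in $\cC^{1,\alpha}$, their Jacobi fields converge to these locally in measure. For a.e.\ $z$, the geodesic $\gamma_z|_{[0,T]}$ is not shortest if some $t\in(0,T)$ is conjugate to $0$.
\item Let $g\in\cC^{1,\alpha}$, $\alpha>1-1/n$. For a.e.\ $z$, every geodesic that has the same velocity vector as $\gamma_z$ at some time coincides with $\gamma_z$. Moreover, near each of its points, $\gamma_z$ is the unique shortest curve between any two of its points.
\end{enumerate}
\end{thm}

\begin{proof}
By time reversal, it suffices to consider $t\ge0$. A \emph{moving chart} is a smooth map $\Psi:[0,\infty)\times\R^n\to M$ such that each $\Psi(t,\cdot)$ is an open embedding. Such charts are provided by the exponential map of a smooth metric along smooth curves. Countably many of them suffice to contain every continuous curve on a compact interval.

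In a moving chart on $[0,T]$, after a cut-off and a rescaling of time, the geodesic equation has the form \eqref{eq:ode} with $d=n$ and $F\in\cX^s$. The $g_\eps$ give a regularization of $F$. Call a geodesic regular if it is a regular solution for each of these charts, each rational $T$ and each of a sequence of exhausting cut-offs, whenever it stays in the region where the cut-off equals one. By Prop.~\ref{prop:boot}, diffuse families of geodesics are concentrated on regular ones.

Suppose that two regular geodesics have the same initial vector and agree on $[0,t_0]$. They lie in a common chart up to some rational $T>t_0$, and so they agree on $[0,T]$ by \eqref{eq:lip}. Hence they coincide. The $g_\eps$-geodesics have bounded speed and acceleration, and their flows preserve Liouville measures that converge to that of $g$. So the compactness argument of Thm.~\ref{thm:flow} applies. Invariance of the measure and the group law pass to the limit. This proves (i).

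For (ii), apply Thm.~\ref{thm:diff} in each moving chart, and apply Thm.~\ref{thm:jacobi}(ii) to the energy. A competitor with smaller energy than a geodesic is also shorter, by Cauchy-Schwarz.

For (iii), use local coordinates $(t,x)\in\R\times\R^{n-1}$. Geodesics transversal to the slices $t=\text{const}$ are graphs that solve an equation \eqref{eq:ode} with $d=n-1$ and $\alpha$-H\"older $F,F_v$. Cover the unit tangent bundle by finitely many open sets on which this description holds, with cut-off equal to one. By Thm.~\ref{thm:flow}(i) and Fubini's theorem, almost every vector in such a set is tangent to a solution satisfying Thm.~\ref{thm:unique}.

Since $\Phi$ preserves the measure, for a.e.\ $z$ the direction of $\dot\gamma_z$ avoids all the exceptional sets at a dense set of times. By Thm.~\ref{thm:unique}(i), $\gamma_z$ therefore coincides with such a solution near each of its points, and no geodesic branches off it. Finally, shortest curves of a $\cC^1$ metric are geodesics \cite{HW}. A shortest curve between nearby points of $\gamma_z$ has bounded acceleration, so it is a graph that is $\cC^1$-close to $\gamma_z$. By Thm.~\ref{thm:unique}(ii), it equals $\gamma_z$.
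\end{proof}

\begin{rem}
\begin{enumerate}
\item In coordinates, the Jacobi operator $R(\cdot,v)v$ of a $\cC^{1,\alpha}$ metric consists of continuous terms and of $x$-derivatives of the functions $\Gamma^i_{jk}v^lv^m$. For $\alpha>1/2$, Thm.~\ref{thm:diff}(ii) thus restricts it canonically to almost every geodesic.
\item Thms.~\ref{thm:flow}, \ref{thm:diff} and \ref{thm:unique} do not involve a signature. They apply locally to Lorentzian metrics and to arbitrary affine connections.
\item The embeddings of \cite{LLG} are convolutions with kernels that have shrinking supports and bounded $L^1$ norms. So Thm.~\ref{thm:geo} applies to the resulting nets, and the limits depend neither on the mollifier nor on the gauge.
\end{enumerate}
\end{rem}

\subsection{Sharpness of the exponent}

We build a metric on $\mathbb T^2=(\R/2\pi\mathbb Z)^2$, with coordinates $(t,x)$, from a sequence of thin lenses. For $j\ge j_0$, where $j_0$ is large, put
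\[
t_j:=2^{-j},\qquad\ell_j:=2^{-5j},\qquad\lambda_j:=2^{j^2},\qquad a_j:=\pi2^{j-1}/\lambda_{j-1}.
\]
These are the position, width, frequency and deflection of the $j$-th lens. Note that $\lambda_j\ell_ja_j$, $a_{j+1}/a_j$ and $\lambda_{j-1}/\lambda_j$ are all $O(4^{-j})$. Factors $2^{O(j)}$ are negligible against positive powers of $\lambda_j$.

Let $S_j(q)=\sum_{m\ne0}c_me^{imq}$ be the mollification of $\sgn\sin q$ at scale $2^{-j}$, so that $\sum|c_m|\le Cj$. Define a real periodic function $P_j$ of mean zero by
\[
P_j'(q):=\sum_{m\ne0}c_m\sqrt{|m|/2\pi}\;e^{i\frac\pi4\sgn m}e^{imq}.
\]
By Fresnel's integral,
\begin{equation}\label{eq:fresnel}
\int_\R P_j'(q-\varsigma^2/2)\dd\varsigma=S_j(q).
\end{equation}
Moreover, $\sum|m|^2|c_m|\le2^{O(j)}$, and hence $\|P_j\|_{\cC^2}\le2^{O(j)}$. Choose $\chi\in\cC_c^\infty(-3,3)$ with $\chi(\sigma)=(1+\sigma^2)^{-2}$ for $|\sigma|\le2$, and set
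\[
\phi_j(t,x):=\frac{a_j}{\sqrt{\lambda_j\ell_j}}\,\chi(\sigma)\,P_j\big(\lambda_j(x-\ell_j\sigma^2/2)\big),\qquad\sigma:=\frac{t-t_j}{\ell_j}.
\]
The $\phi_j$ are supported in the disjoint strips $|t-t_j|\le3\ell_j$. We have $\|\phi_j\|_{\cC^1}\le\lambda_j^{-1/2}2^{O(j)}$ and $\|\phi_j\|_{\cC^2}\le\lambda_j^{1/2}2^{O(j)}$. By interpolation, $\sum\phi_j$ converges in $\cC^{1,\alpha}$ for every $\alpha<1/2$.

The ripples of a lens are parabolas. A line is tangent to exactly one of them, and its deflection is decided there.

\begin{lem}\label{lem:lens}
Let a geodesic of $e^{2\phi_j}(\mathrm dt^2+\mathrm dx^2)$ enter the $j$-th strip along the line $x=y+v(t-t_j)$, $|v|\le3/2$, and put $q:=y+\ell_jv^2/2$. Then it leaves along a line $x=y'+v'(t-t_j)$ with $|v'-v|\le Cja_j$ and $|y'-y|\le Cj\ell_ja_j$. If $\dist(\lambda_jq,\pi\mathbb Z)\ge2^{1-j}$, then
\[
v'-v=a_j\big(\sgn\sin(\lambda_jq)+O(4^{-j})\big).
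\]
\end{lem}

\begin{proof}
We drop the index $j$. The geodesic is a graph with $\ddot x=(1+\dot x^2)(\phi_x-\dot x\phi_t)$. So $|\dot x|\le2$ and $|\ddot x|\le\lambda^{-1/2}2^{O(j)}$ throughout the strip. With $\psi:=x-\ell\sigma^2/2$ and $b:=(1+\dot x^2)(1+\dot x\sigma)\chi(\sigma)$, we have
\begin{equation}\label{eq:lens}
\ddot x=a\sqrt{\lambda/\ell}\;b\,P'(\lambda\psi)+O\big(a\lambda^{-1/2}2^{O(j)}\big).
\end{equation}
Here $\dot\psi=\dot x-\sigma$ and $\ell\ddot\psi=-1+O(\lambda^{-1/2}2^{O(j)})$. Thus $\psi$ has a unique maximum $q_*=\psi(t_*)$. At $t_*$ we have $\sigma=\dot x$, hence $b(t_*)=1$. Also $|b|\le C$ and $|\dot b|\le C/\ell$.

Apply van der Corput's second derivative test \cite[Ch.~VIII]{Ste} to each Fourier mode of $P'$ in \eqref{eq:lens}. This gives $|\dot x-v|\le Ca\sum|c_m|\le Cja$ in the strip, and the first two bounds follow. Since $q$ is the maximum of $\psi$ computed for the incoming line, we also get $\lambda|q_*-q|\le Cj\lambda\ell a\le2^{-j}$.

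Now substitute $t=t_*+\sqrt{\ell/\lambda}\,\varsigma$. The main term of \eqref{eq:lens} integrates to $a\int b\,P'(\lambda\psi)\dd\varsigma$. For $|\varsigma|\le\lambda^{1/8}$, both $b-1$ and $\lambda\psi-(\lambda q_*-\varsigma^2/2)$ are $O(\lambda^{-1/4}2^{O(j)})$. By the first derivative test, the range $|\varsigma|>\lambda^{1/8}$ contributes $O(\lambda^{-1/8}2^{O(j)})$, both to this integral and to \eqref{eq:fresnel}. Therefore
\[
v'-v=a\big(S(\lambda q_*)+O(\lambda^{-1/8}2^{O(j)})\big).
\]
Under the last assumption of the lemma, $S(\lambda q_*)=\sgn\sin(\lambda q)$.
\end{proof}

\begin{thm}\label{thm:sharp}
The smooth metrics $g_k:=\exp\big(2\sum_{j=j_0}^k\phi_j\big)(\mathrm dt^2+\mathrm dx^2)$ converge to a metric $g$ in $\cC^{1,\alpha}$, for every $\alpha<1/2$, and:
\begin{enumerate}
\item There is a set of positive measure in $T\mathbb T^2$ each of whose elements is the initial vector of two distinct geodesics of $g$.
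\item No subsequence of the geodesic flows of $g_k$ converges locally in measure.
\end{enumerate}
\end{thm}

\begin{proof}
Consider the $g_k$-geodesic that has position and slope $z\in B:=(\R/2\pi\mathbb Z)\times[-1,1]$ at $t=0$. It meets the lenses in the order $k,k-1,\dots,j_0$. Between them, its slope stays in $[-3/2,3/2]$. Let $y_j,v_j,q_j$ describe the line along which it enters lens $j$, and let $V_k(z)$ be its slope after lens $j_0$.

By Liouville's theorem, the map $z\mapsto(y_j,v_j)$ is injective and preserves the measure $(1+v^2)^{-3/2}\dd y\dd v$. Hence the set
\[
B_k:=\{z\in B:\ \dist(\lambda_jq_j,\pi\mathbb Z)\ge3\cdot2^{-j}\text{ for }j_0\le j\le k\}
\]
satisfies $|B\setminus B_k|\le C2^{-j_0}\le|B|/2$.

Let $z\in B_k$, and mark by a tilde the quantities belonging to $\tilde z:=z+(\pi/\lambda_k,0)$, lifting $x$ to $\R$. We claim that for $j=k,k-1,\dots,j_0$
\begin{equation}\label{eq:ind}
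\big|\lambda_j|\tilde y_j-y_j|-\pi\big|\le2^{-j-1},\qquad|\tilde v_j-v_j|\le3a_{j+1}.
\end{equation}
This is clear for $j=k$. If it holds for $j$, then $\lambda_j(\tilde q_j-q_j)$ is within $2^{-j}$ of $\pm\pi$. By Lem.~\ref{lem:lens}, the two geodesics are deflected in opposite directions, and so
\[
|\tilde v_j'-v_j'|=2a_j\big(1+O(4^{-j})\big).
\]
Since $v_{j-1}=v_j'$ and $y_{j-1}=y_j'+2^{-j}v_j'$, it follows that
\[
|\tilde y_{j-1}-y_{j-1}|=2^{-j}|\tilde v_j'-v_j'|+O(1/\lambda_j)=\frac\pi{\lambda_{j-1}}\big(1+O(4^{-j})\big).
\]
This proves \eqref{eq:ind} for $j-1$. At the last lens we obtain
\begin{equation}\label{eq:gap}
|V_k(\tilde z)-V_k(z)|\ge a_{j_0}\qquad\text{for all }z\in B_k .
\end{equation}

The set of $z$ that lie in infinitely many $B_k$ has measure at least $|B|/2$. For such $z$, the Arzel\`a-Ascoli theorem and \eqref{eq:gap} give two $g$-geodesics with data $z$ and different final slopes. Continuing them backwards into the flat region $t<0$ and varying the speed proves (i).

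If a subsequence of the flows converged locally in measure, the corresponding $V_k$ would converge in $L^1(B)$. Then $V_k(\cdot+(\pi/\lambda_k,0))-V_k$ would tend to zero in $L^1(B)$, contradicting \eqref{eq:gap}.
\end{proof}

Products with flat factors give examples in every higher dimension, also in Lorentzian signature. After a cut-off, the equation for the graphs has $F\in\cX^s_c$ for all $s<1/2$. So the exponent in Thm.~\ref{thm:flow} is sharp as well.

\section{Conclusions}

Our findings are the following.
\begin{enumerate}
\item The critical regularity of the force for almost everywhere well-posedness of second order equations is half a derivative. For metrics and Lagrangians it is $\cC^{1,1/2}$.
\item Above this threshold, the distributional second derivatives of the Lagrangian can be restricted to almost every extremal. Jacobi fields, the second variation and Jacobi's necessary condition then keep their classical meaning.
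\item The same threshold governs the passage from nets of smooth metrics back to the given one. Above it, flows and Jacobi fields have canonical limits in measure. Below it, even subsequences of the flows may fail to converge.
\end{enumerate}
Three questions are not settled here.
\begin{enumerate}[resume]
\item We do not know what happens at the endpoint $s=1/2$, or $\alpha=1/2$.
\item For $n\ge3$ and $1/2<\alpha\le1-1/n$, uniqueness is proved among diffuse families. We do not exclude that exceptional geodesics branch off typical ones in this range.
\item Null vectors of a Lorentzian metric form a set of measure zero. A theory for almost every light ray would require a version of Thm.~\ref{thm:smooth} with velocities on the light cone.
\end{enumerate}

\end{document}
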